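\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Birational actions of $G_n$ and of its arithmetic subgroups]{Birational actions of the group generated by the linear maps and the standard involution, and of its arithmetic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

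\begin{abstract}
Let $n\geq 3$, and let $G_n(\C)$ be the group generated by $\mathrm{Aut}(\PP^n_\C)$ and the standard involution. We describe the generic orbits of all its birational actions, on complex varieties of any dimension and with no continuity assumption. We do the same for an explicit finitely generated subgroup defined over $\Z$, and we prove that every birational action of this subgroup extends to $G_n(\C)$. Each nontrivial action is faithful, and has a symmetric power of $\PP^n_\C$ as a factor.
\end{abstract}

\maketitle

\section{Introduction}

Homomorphisms from Cremona groups to a group $\Bir(X)$ have mostly been studied when $X$ has small dimension. Cantat classifies the abstract actions of $\mathrm{PGL}(n+1;\C)$ in dimension at most $n$ (\cite{Ca}). Cantat and Xie obtain the bound $\dim X\geq n$ for faithful actions of finite index subgroups of $\SL(n+1;\Z)$ (\cite{CX}). Urech treats the actions of $\Bir(\PP^n_\C)$ in dimension $n+1$ that are algebraic on $\mathrm{PGL}(n+1;\C)$ (\cite{Ur1}). In larger dimension there are unexpected actions of $\Bir(\PP^2_\C)$, found by Gizatullin (\cite{Gi}).

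This article is about Coble's group $G_n(\Bbbk)=\langle\sigma_n,\mathrm{Aut}(\PP^n_\Bbbk)\rangle$, where $\sigma_n=(1/x_1,\ldots,1/x_n)$ in affine coordinates, and about some of its subgroups. \emph{Throughout, $n\geq 3$, $\Bbbk$ is a field of characteristic zero, $\Lambda$ is a subring of $\Bbbk$ that spans $\Bbbk$ over $\Q$, and $X$ is an irreducible complex variety.} Let $E_n(\Lambda)$ be the group generated by the elementary matrices of size $n+1$ over $\Lambda$, acting on $\PP^n_\Bbbk$, and by
\[
\iota=(-1/x_1,x_2,\ldots,x_n),\qquad (x_1+r\,x_2x_3\cdots x_n,\,x_2,\ldots,x_n),\quad r\in\Lambda .
\]
If $\Bbbk$ is algebraically closed, then $E_n(\Bbbk)=G_n(\Bbbk)$ (Lemma \ref{lem:gen}). At the other extreme, $E_n(\Z)$ is a finitely generated subgroup of $G_n(\C)$.

\medskip

D\'eserti proves that an automorphism of $\Bir(\PP^n_\C)$ is given on $G_n(\C)$ by a conjugation and a field automorphism, and that $G_n(\C)$ has no nontrivial linear representation (\cite[Theorems D and A]{De}). The first statement, and the second one for complex representations, are special cases of a result about arbitrary homomorphisms. We write ${}^\kappa g$ for the map obtained by applying a field morphism $\kappa$ to the coefficients of $g$.

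\begin{theoalph}\label{thm:A}
Assume that $\Bbbk$ is algebraically closed, or algebraic over $\Q$. Let $\rho\colon E_n(\Lambda)\to\Bir(X)$ be a nontrivial homomorphism. There exist a field morphism $\kappa\colon\Bbbk\to\C$, an integer $m\geq 1$, and a dominant rational map $\pi\colon X\dashrightarrow\mathrm{Sym}^m(\PP^n_\C)$ such that
\[
\pi\circ\rho(g)={}^\kappa g\circ\pi\qquad\forall\,g\in E_n(\Lambda).
\]
In particular $\rho$ is injective and $\dim X\geq n$. If $\dim X=n$, then $m=1$ and $\pi$ is birational.
\end{theoalph}

Chen and Mann describe the orbits of actions of diffeomorphism groups by means of jets over configurations of points (\cite{CM}). Our models are similar. Let $A$ be a finite-dimensional commutative algebra over a field $\Omega$, and let $\alpha\colon\Bbbk\to A$ be a ring morphism. Denote by $P_A$ the space $A^n$, seen as an affine space over $\Omega$. A map $g\in\Bir(\PP^n_\Bbbk)$ acts birationally on $P_A$: apply $\alpha$ to its coefficients and evaluate it on $A^n$. This \textbf{\textit{tautological action}} commutes with the group $\mathrm{Aut}(A,\alpha)$ of the $\Omega$-automorphisms of $A$ that fix $\alpha(\Bbbk)$ pointwise. Products of fields give configurations, truncated polynomial rings give jets, and $\alpha$ may involve derivations of $\Bbbk$.

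\begin{theoalph}\label{thm:B}
Let $\rho\colon E_n(\Lambda)\to\Bir(X)$ be a homomorphism. Let $\Omega$ be an algebraic closure of $\C(X)$, and let $O\subset X_\Omega$ be the Zariski closure of the orbit of the generic point of $X$. There exist a pair $(A,\alpha)$ and a closed subgroup $K$ of $\mathrm{Aut}(A,\alpha)$ such that $O$ is equivariantly birational to $Z/K$, where
\begin{itemize}
\item $Z=P_A$ if $n$ is even;
\item if $n$ is odd, $Z$ is a cover of $P_A$ to which both actions lift, obtained by extracting square roots of products of the determinants $\delta_j$ of \S\ref{subsec:B}.
\end{itemize}
\end{theoalph}

As $O$ dominates $X$, the action $\rho$ is a factor of the action on $Z$. We deduce an analogue of Margulis superrigidity.

\begin{theoalph}\label{thm:C}
Every homomorphism $E_n(\Z)\to\Bir(X)$ extends to a homomorphism $G_n(\C)\to\Bir(X)$.
\end{theoalph}

Theorem \ref{thm:A} is false for $G_2(\C)$, and the square roots in Theorem \ref{thm:B} are needed for every odd $n$ (\S\ref{subsec:ex}). The group cannot be replaced by the whole Cremona group, since $\Bir(\PP^3_\C)$ has non-standard automorphisms (\cite{Zi}). We prove nothing in positive characteristic.

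\subsubsection*{Organisation of the article}
In \S\ref{sec:roots} we generate $E_n(\Lambda)$ by elements attached to Demazure roots. In \S\ref{sec:unip} we show, using an inequality for the degrees of commuting maps, that their images lie in algebraic flows. In \S\ref{sec:lie} these flows are assembled into an action of the Lie algebra of vector fields on the torus. The three theorems are proved in \S\ref{sec:class}.

\section{Unipotent maps and root elements}\label{sec:roots}

\subsection{Some definitions}

Set $E=E_n(\Lambda)$, $L=\C(X)$, $N=\dim X$, and fix $\rho\colon E\to\Bir(X)$. A birational map $g$ acts on functions by $\varphi\mapsto\varphi\circ g^{-1}$, so our groups are groups of field automorphisms. Vector fields are derivations, and $\Der(L)$ is the space of $\C$-derivations of $L$.

A map $g\in\Bir(X)$ is \textbf{\textit{unipotent}} if for each $\varphi\in L$ there is $\Phi\in L(t)$ such that $\Phi(j)=g^j\varphi$ for all $j\in\Z$. It suffices to check this on generators of $L$. Then $\varphi\mapsto\Phi$ is a rational action of the additive group. It is the \textbf{\textit{flow}} $g^t=\exp(t\log g)$ of the derivation $\log g\colon\varphi\mapsto\Phi'(0)$. Conversely, a derivation whose formal exponential sends $L$ into $L(t)$ is the logarithm of a unipotent map (\emph{see} \cite{DL}).

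A rational function of $t$ is determined by its values at the integers, and is defined over any field containing them. This gives the following facts.
\begin{enumerate}
\item[(U1)] Logarithms are compatible with conjugation. A product of commuting unipotent maps is unipotent.
\item[(U2)] If the $g_i$ are unipotent and $g_1^j\cdots g_k^j=\mathrm{id}$ for all $j\in\Z$, then $\sum\log g_i=0$.
\item[(U3)] If $g$ is unipotent and $\xi\in\Der(L)$, then $g^j\xi g^{-j}$ is a rational function of $j$, with derivative $[\log g,\xi]$ at $0$.
\item[(U4)] If $g^q$ is unipotent for some $q\geq1$, set $g_u=(g^q)^{1/q}$ and $g_s=gg_u^{-1}$. Then $g_s$ has finite order. Both $g_s$ and $g_u$ commute with the centralizer of $g$, and are defined over any field of definition of $X$ and $g$.
\end{enumerate}

\subsection{A set of generators}

For $v\in\Bbbk^n$ set $\partial_v=\sum v_ix_i\,\partial/\partial x_i$. For $a,b\in\Z^n$ one has
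\begin{equation}\label{eq:bracket}
[x^a\partial_v,x^b\partial_w]=x^{a+b}\partial_{\pair{b}{v}w-\pair{a}{w}v}.
\end{equation}
Let $\mathbf 1=(1,\ldots,1)$, and let $(\epsilon_i)$ be the standard basis of $\Z^n$. For a primitive vector $a\in\Z^n$ set
\[
V_a=\big\{v\in\Z^n\,\big\vert\,\pair{a}{v}=-1,\text{ and $\pair{\mathbf 1}{v}$ is odd if $n$ is odd}\big\}.
\]
This is a nonempty coset of a subgroup of $\Z^n\cap a^\perp$ containing $2\Z^n\cap a^\perp$. The \textbf{\textit{root elements}} (compare \cite{Dem}) are
\[
u_{a,v}(r)=\exp(rx^a\partial_v)\colon x^m\mapsto x^m(1+rx^a)^{\pair{m}{v}},\qquad v\in V_a,\ r\in\Lambda .
\]
If $f$ is a Laurent polynomial in $x_2,\ldots,x_n$, then $s(f)$ denotes the shear $x_1\mapsto x_1+f$.

\begin{lem}\label{lem:gen}
The root elements generate $E$, and each of them is conjugate in $E$ to a shear $s(rx^m)$. If $\Lambda=\Bbbk$ is algebraically closed, then $E=G_n(\Bbbk)$.
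\end{lem}

The computations with monomial maps below are close to those of \cite{BH}.

\begin{proof}
The elementary matrices and the shears $s(rx^m)$ are root elements, with $v=\epsilon_i$ or $v=-\mathbf 1$. The map $\iota$ is a product of three root elements with $(a,v)=\pm(-\epsilon_1,\epsilon_1)$.

For the converse, consider monomial maps up to the signs of their components. The group $E$ contains the permutations of the homogeneous coordinates and the inversions $x_i\mapsto 1/x_i$. So it contains $(x_1,x_1x_2,\ldots,x_1x_n)$. Taking a commutator with an inversion, we get the maps $x_j\mapsto x_i^2x_j$.

Commutators of $s(rx_2\cdots x_n)$ with translations give $s(rx^m)$ for every squarefree monomial $x^m$. Conjugating by the maps $x_1\mapsto x_i^2x_1$ gives every Laurent monomial. Permutations give the shears in the other variables. Whitehead's identity in $\SL(2;\Z[x_1^{\pm1}])$ now shows that $(x_2,x_3)\mapsto(x_1x_2,x_3/x_1)$ is in $E$.

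Conjugation by these monomial maps allows us to permute the entries of $v$, to change their signs, to add $2v_i$ to another entry, and to add $\pm v_i$ to two other entries. These moves preserve the parity of $\pair{\mathbf 1}{v}$. By Euclid's algorithm they reduce a primitive $v$ to a vector with entries $0$ and $1$, and then to $\epsilon_1$ or $\epsilon_1+\epsilon_2$. For $v\in V_a$ the second case occurs only if $n$ is even. Then $-\mathbf 1$ also reduces to $\epsilon_1+\epsilon_2$, and a permutation of the homogeneous coordinates sends $-\mathbf 1$ to $\epsilon_1$. So we always reach $v=\epsilon_1$, that is, a shear.

Let $\Lambda=\Bbbk$ be algebraically closed. Then $E$ contains $\mathrm{PGL}(n+1;\Bbbk)$ and $\sigma_n$. Conversely $\iota$ is a product of translations and of a conjugate of a translation by $\sigma_n$, and $G_n(\Bbbk)$ contains the tame automorphisms (\cite[Proposition B]{De}, \cite{BH}).
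\end{proof}

If $v$ and $v+z$ are in $V_a$, then
\begin{equation}\label{eq:mu}
\mu_{a,z}(r)=u_{a,v+z}(r)\,u_{a,v}(r)^{-1}\colon x^m\mapsto x^m(1+rx^a)^{\pair{m}{z}}
\end{equation}
does not depend on $v$. In particular, for $z\in2\Z^n\cap a^\perp$, the group $E_n(\Z)$ contains
\begin{equation}\label{eq:transv}
\mu_{a,z}(1)\,\mu_{-a,z}(1)^{-1}\colon x^m\mapsto x^{m+\pair{m}{z}a}.
\end{equation}

\section{The images of the root elements}\label{sec:unip}

The goal of this section is the following statement.

\begin{thm}\label{thm:unip}
The image by $\rho$ of every root element is unipotent.
\end{thm}

\subsection{Degrees of commuting maps}

Assume that $X$ is projective, with $N\geq 1$, and let $H$ be an ample class. We use real numerical classes of Cartier divisors on birational models of $X$, identified with their pull-backs. Write $D\leq D'$ if $D'-D$ is pseudo-effective. Siu's inequality (\cite[Theorem 2.2.15]{La}) says that if $D$ and $D'$ are nef and $D'$ is big, then
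\[
D\leq N\,\frac{(D\cdot D'^{N-1})}{(D'^N)}\,D'.
\]
Set $\|g\|=\inf\{t\,\vert\, g^*H\leq tH\}$. This quantity is submultiplicative. Up to bounded factors it equals the degree $(g^*H\cdot H^{N-1})$, and does not depend on $(X,H)$; \emph{see} \cite{Da}.

\begin{lem}\label{lem:radon}
Let $D_0,\ldots,D_N$ be big and nef. There is a convex combination $D=\sum\lambda_iD_i$ such that $D\leq N(N+1)(D-\lambda_jD_j)$ for all $j$.
\end{lem}

\begin{proof}
Let $F_j$ be the closed set of points $\lambda$ of the simplex where $(D-\lambda_jD_j)^N\geq D^N/(N+1)$. It contains the face $\lambda_j=0$. Each monomial in the expansion of $D^N$ is nonnegative and omits an index, so the $F_j$ cover the simplex.

Suppose that they have no common point. After normalization, $\lambda\mapsto(\mathrm{dist}(\lambda,F_j))_j$ sends the simplex to its boundary, and each face to itself. Its restriction to the boundary then has degree one and is null-homotopic, which is absurd. At a common point of the $F_j$, apply Siu's inequality and the bound $D\cdot(D-\lambda_jD_j)^{N-1}\leq D^N$.
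\end{proof}

The point of the next lemma is that the exponent of $M$ does not depend on $k$. Its proof imitates that of Helly's theorem.

\begin{lem}\label{lem:helly}
Let $g_1,\ldots,g_k\in\Bir(X)$ commute, and assume that $\|g_i^j\|\leq 2^jM$ for all $i$ and all $j\geq0$. Then $\|g_1\cdots g_k\|\leq cM^N$, where $c$ depends only on $k$ and $N$.
\end{lem}

\begin{proof}
We claim that for each set $I$ of $\ell$ indices there is a nef class $D$ with
\[
H\leq D\leq(2M)^NH,\qquad g_i^*D\leq c_\ell D\quad\forall\,i\in I,
\]
where $c_\ell$ depends only on $\ell$ and $N$. For $\ell=k$ this gives $(g_1\cdots g_k)^*H\leq c_k^k(2M)^NH$, as required.

If $\ell\leq N$, start from $H$. For each $i\in I$ in turn, replace the current class $D'$ by $D=\sum_{j=0}^J4^{-j}(g_i^j)^*D'$. The upper bound is multiplied by at most $2M$, and for $J$ large
\[
g_i^*D\leq4D+4^{-J}(g_i^{J+1})^*D'\leq 5D.
\]
The inequalities obtained for the previous indices persist, because the maps commute.

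If $\ell>N$, choose distinct $i_0,\ldots,i_N$ in $I$. By induction there is a class $D_j$ suitable for $I\smallsetminus\{i_j\}$. Let $D$ be given by Lemma \ref{lem:radon}. Then
\[
g_{i_j}^*D\leq N(N+1)\,g_{i_j}^*(D-\lambda_jD_j)\leq N(N+1)c_{\ell-1}D,
\]
and the other required inequalities are preserved by convex combinations.
\end{proof}

\begin{lem}\label{lem:slow}
If $g\in\SL(n+1;\Z)$ is an elementary matrix, then $\|\rho(g^j)\|=O(|j|^\varepsilon)$ for every $\varepsilon>0$.
\end{lem}

\begin{proof}
The word length of $g^j$ in $\SL(n+1;\Z)$ is $O(\log|j|)$ (\cite{LMR}). Hence $\|\rho(g^j)\|=O(|j|^C)$ for some $C$. By \eqref{eq:transv} each $s(x_2^e)$ is conjugate to $s(1)$ or to $s(x_2)$, so it satisfies this estimate with the same $C$.

Fix $d\geq 1$. Let $m\geq2$ and $|\ell|<m^{d+1}$, and write $\ell=\sum_{e=0}^db_em^e$ with $|b_e|<m$. One has
\[
\sum_{i=0}^e(-1)^{e-i}\binom ei(x_2+im)^e=e!\,m^e .
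\]
So $s(d!\,\ell)$ is a product of at most $(d+1)^2$ commuting shears $h=s\big(b(x_2+im)^e\big)$, with $0\leq i\leq e\leq d$ and $b=O_d(m)$. The translation of $x_2$ by $im$ conjugates $h$ to $s(x_2^e)^b$. Thus $\|\rho(h^j)\|\leq2^jM$ for all $j\geq 0$, with $M=O_d(m^{3C})$.

Lemma \ref{lem:helly} gives $\|\rho(s(d!\,\ell))\|=O_d(m^{3CN})$. Therefore $\|\rho(s(1)^j)\|=O_d(|j|^{3CN/(d+1)})$. Finally $d$ is arbitrary, and $g$ is conjugate to a power of $s(1)$.
\end{proof}

\subsection{Actions with slow growth}

We combine the pseudo-regularization method of Cantat and Cornulier (\cite{CC}) with a dimension count used by Urech for polynomial automorphisms (\cite{Ur2}).

\begin{pro}\label{pro:gap}
Let a finite index subgroup $\Gamma$ of $\SL(3;\Z)$ act birationally on $X$. Assume that $\|g^j\|=O(|j|^\varepsilon)$ for every elementary matrix $g\in\Gamma$ and every $\varepsilon>0$. Then some nontrivial elementary matrix of $\Gamma$ acts as a unipotent map.
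\end{pro}

\begin{proof}
We argue by induction on $N$, the case $N=0$ being trivial. We may replace $\Gamma$ by finite index subgroups. Infinite normal subgroups of $\Gamma$ have finite index (\cite{Ma}). So the abelian quotients of $\Gamma$ are finite, and:
\begin{itemize}
\item[$(*)$] an action of $\Gamma$ on a finitely generated abelian group has finite image if the $j$-th powers of the elementary matrices have norm $o(|j|)$.
\end{itemize}
Indeed these matrices then act with finite order, by Kronecker's theorem.

Assume first that a finite index subgroup fixes a nonconstant function $\varphi$. Shrinking $\Gamma$, we may assume that it fixes the algebraic closure $F$ of $\C(\varphi)$ in $L$. It acts on the geometric generic fibre, an irreducible variety of dimension $N-1$ over $\overline F\simeq\C$. The growth condition still holds there, since pseudo-effective classes restrict to pseudo-effective classes. By induction some nontrivial elementary matrix $g$ is unipotent on this fibre. For $\psi\in L$ the rational function $j\mapsto g^j\psi$ takes its values in $L$, so it lies in $L(t)$. Hence $g$ is unipotent on $X$.

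Assume now that no finite index subgroup fixes a nonconstant function, and take $X$ smooth and projective. View the prime divisors of $X$ as divisorial valuations of $L$. Each element of $\Gamma$ changes this set of valuations by a finite set. As $\Gamma$ has property (T), it differs by a finite set from a $\Gamma$-invariant set $\mathcal S$ of divisorial valuations (\emph{see} \cite{CC}). After blowing up, $\mathcal S$ consists of all the prime divisors of $X$ except $B_1,\ldots,B_r$. Note that if $Y\in\mathcal S$, then $g(Y)$ has degree $O_Y(\|g^{-1}\|)$. We apply $(*)$ three times.

\begin{itemize}
\item The norm of $g^*$ on holomorphic $1$-forms is $O(\|g\|^{1/2})$, because $\mathbf{i}\,\omega\wedge\overline\omega$ is bounded by a multiple of a K\"ahler form. So a finite index subgroup acts on the Albanese variety by translations, and a smaller one acts trivially. The Albanese map is therefore constant, and $\mathrm{Pic}(X)$ is finitely generated.

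\item The functions whose divisor is supported on $\bigcup B_i$ form, modulo $\C^*$, a lattice to which $(*)$ applies. A finite index subgroup multiplies them by constants, and a smaller one fixes them. So they are constant, and the $B_i$ are linearly independent in $\mathrm{Pic}(X)\otimes\mathbb R$.

\item The group $\mathrm{Pic}(X)/\langle B_i\rangle$ is the quotient of the free abelian group on $\mathcal S$ by the principal divisors. So $\Gamma$ acts on it, and by $(*)$ we may assume that this action is trivial.
\end{itemize}

Take for $H$ a very ample effective divisor with components in $\mathcal S$. Let $V$ be the space of $\varphi\in L$ such that $\mathrm{div}\,\varphi+H\geq0$ along $\mathcal S$. For $g\in\Gamma$ there is a function $\psi_g$, unique up to a scalar, whose divisor along $\mathcal S$ is $g(H)-H$. The operators $\tilde g\varphi=\psi_g\cdot g\varphi$ define a projective representation of $\Gamma$ on $V$.

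Let $g$ be elementary, and let $\varphi\in V\smallsetminus\{0\}$. Let $Y$ be the part of $\mathrm{div}\,\varphi+H$ along $\mathcal S$. Then
\[
\mathrm{div}(\tilde g^j\varphi)=g^j(Y)-H+\sum_i b_{ij}B_i .
\]
The effective divisor $g^j(Y)$ has degree $O(j^\varepsilon)$, so its class has norm $O(j^\varepsilon)$. As the $B_i$ are independent, $b_{ij}=O(j^\varepsilon)$. Thus $\varphi,\tilde g\varphi,\ldots,\tilde g^j\varphi$ lie in a space $H^0\big(X,H+O(j^\varepsilon)\sum B_i\big)$, of dimension $O(j^{N\varepsilon})$. For $\varepsilon<1/N$ and $j$ large they are linearly dependent. Hence $\tilde g$ is locally finite on $V$.

For a suitable $q$, the upper unitriangular matrices congruent to the identity modulo $q$ form a subgroup of $\Gamma$. It is a product of three cyclic groups generated by elementary matrices. So it preserves a finite-dimensional subspace $V'\supset H^0(X,H)$ of $V$. By the Lie--Kolchin theorem some nontrivial element of its derived group is unipotent in $\mathrm{PGL}(V')$. This element is an elementary matrix. It is unipotent on $X$, since ratios of elements of $V'$ generate $L$.
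\end{proof}

\subsection{Proof of Theorem \ref{thm:unip}}

Let $\mathcal V$ be the set of $f\in\Lambda[x_2^{\pm1},\ldots,x_n^{\pm1}]$ such that a positive power of $\rho(s(f))$ is unipotent. It is an additive group. It is stable under multiplication by $x_i^{\pm2}$, and under the shears in $x_2,\ldots,x_n$ whenever the result is a Laurent polynomial. By Lemma \ref{lem:slow} and Proposition \ref{pro:gap} it contains $x_2,\ldots,x_n$. Hence it contains $rx^m$ if some $m_i$ is zero, and then if some $m_i$ is even. Multiplying $2x_2x_3=(x_2+x_3)^2-x_2^2-x_3^2$ by $rx_4\cdots x_n$ gives the remaining case. So $\mathcal V$ is the whole ring.

Fix $r\in\Lambda$, and set $U=\Z[x_2^{\pm1},\ldots,x_n^{\pm1}]$. By (U4), $\chi(f)=\rho(s(rf))_s$ defines a homomorphism on $U$ whose image is an abelian torsion group. The shears $s(rf)$ lie in the finitely generated group $\langle E_n(\Z),s(rx_2\cdots x_n)\rangle$. So $X$ and all the $\chi(f)$ are defined over one finitely generated field. Over such a field the finite subgroups of $\Bir(X)$ have bounded order (\cite[Theorem 1.4]{PS}, made unconditional by \cite{Bi}). Thus $\ker\chi$ has finite index in $U$. Being stable under multiplication by the $x_i^{\pm2}$, it contains an ideal $I$ of finite index.

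Each residue field of $U/I$ has a cyclic multiplicative group. As $n-1\geq2$, each maximal ideal of $U/I$ therefore contains $1-x^a$ for some primitive $a$. So $I$ contains a product $F$ of factors $(1-x^a)^2$. By \eqref{eq:mu} the map $x_1\mapsto Fx_1$ is in $E$. Hence $s(rf)$ is conjugate in $E$ to $s(rFf)$, for all $f\in U$. Since $Ff\in I$, the map $\rho(s(rf))$ is unipotent. We conclude with Lemma \ref{lem:gen}.\qed

\section{The Lie algebra of an action}\label{sec:lie}

Let $R=\Bbbk[x_1^{\pm1},\ldots,x_n^{\pm1}]$, and let $W=\Der_\Bbbk(R)$, seen as a Lie algebra over $\Q$. We call \textbf{\textit{root fields}} the $rx^a\partial_v$ with $r\in\Lambda$ and $v\in V_a$.

\begin{thm}\label{thm:lie}
The root fields generate $W$. There is a morphism of Lie algebras over $\Q$
\[
\theta\colon W\to\Der(L)
\]
such that $\theta(\xi)=\log\rho(\exp\xi)$ for every root field $\xi$.
\end{thm}

\subsection{Relations coming from the group}

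By (U2), $\log\rho(u_{a,v}(r))$ is additive in $r$. By (U2) and \eqref{eq:mu}, it is an affine function of $v\in V_a$. The affine span of $V_a$ is a hyperplane that does not contain $0$. So there is a unique $\Q$-linear map $\theta_a\colon\Bbbk^n\to\Der(L)$ such that $\theta_a(rv)=\log\rho(u_{a,v}(r))$ for $r\in\Lambda$ and $v\in V_a$. For $a$ primitive set
\[
e_a(v)=\big(x^a\partial_v,\theta_a(v)\big)\in W\times\Der(L),\qquad\ee_a=e_a(\Bbbk^n).
\]
Let $\g$ be the Lie algebra generated over $\Q$ by the $\ee_a$, and let $\nn$ be the kernel of $\g\to W$. Note that $\nn\cap\ee_a=0$.

If $a$ and $b$ are independent, or opposite and nonzero, the brackets \eqref{eq:bracket} span all the fields $x^{a+b}\partial_y$. Hence $\g\to W$ is onto, and we have to prove that $\nn=0$.

A pair $(a,b)$ is \textbf{\textit{unimodular}} if it is part of a basis of $\Z^n$. A vector is \textbf{\textit{special}} if $n$ is odd and the vector is congruent to $\mathbf 1$ modulo $2$.

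\begin{lem}\label{lem:rel}
Let $(a,b)$ be unimodular.
\begin{enumerate}
\item If neither $a$ nor $b$ is special, then $\ee_{a+b}\subset[\ee_a,\ee_b]$.
\item If moreover $a+b$ is not special, then $\ee_{a+b}=[\ee_a,\ee_b]$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the $\Q$-bilinear map
\[
\Delta(v,w)=[e_a(v),e_b(w)]-e_{a+b}\big(\pair bvw-\pair awv\big).
\]
Let $v\in V_a\cap b^\perp$, let $w\in V_b$ with $\ell=\pair aw\geq0$, and set $g=u_{b,w}(r')$. Then
\[
g^j(rx^a\partial_v)g^{-j}=rx^a(1+jr'x^b)^\ell\partial_v
\]
is a sum of commuting root fields. By (U1) and (U2),
\[
\rho(g)^j\,\theta_a(rv)\,\rho(g)^{-j}=\sum_i\binom\ell i j^i\,\theta_{a+ib}(rr'^iv).
\]
By (U3) we get $\Delta(rv,r'w)=0$. These vectors $w$ span $\Q^n$. As $b$ is not special, $V_a\cap b^\perp$ is nonempty and spans $b^\perp$. So $\Delta$ vanishes on $b^\perp\times\Bbbk^n$, and by symmetry on $\Bbbk^n\times a^\perp$. Thus $[\ee_a,\ee_b]$ contains $e_{a+b}(b^\perp)$ and $e_{a+b}(a^\perp)$, which proves (1).

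If $a+b$ is not special, there exists $v\in V_a\cap V_b$. The elements $u_{a,v}(r)$ and $u_{b,v}(r')$ commute, so $\Delta(rv,r'v)=0$. As $v$ lies neither in $a^\perp$ nor in $b^\perp$, we get $\Delta=0$.
\end{proof}

\subsection{Consequences of the Jacobi identity}

Here we use a third dimension, as in Steinberg's computations with elementary matrices.

\begin{lem}\label{lem:prim}
If $a$, $b$ and $a+b$ are primitive, then $[\ee_a,\ee_b]=\ee_{a+b}$.
\end{lem}

\begin{proof}
The vectors $a$ and $b$ are independent, so it is enough to prove the inclusion $\subset$. In the first two cases below, $(a,b,c)$ is part of a basis.

\emph{Assume that $(a,b)$ is unimodular and that $a$ is special.} Lemma \ref{lem:rel}(1) gives $\ee_a\subset[\ee_c,\ee_{a-c}]$. None of $b$, $c$, $b+c$, $a-c$, $a+b-c$, $a+b$ is special. By the Jacobi identity and Lemma \ref{lem:rel}(2),
\[
[\ee_a,\ee_b]\subset[\ee_{b+c},\ee_{a-c}]+[\ee_c,\ee_{a+b-c}]\subset\ee_{a+b}.
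\]
The lemma is now known for all unimodular pairs whose sum is not special.

\emph{Assume that $(a,b)$ is unimodular and that $a+b$ is special.} By Lemma \ref{lem:rel}(1) it suffices to show that any $\zeta\in\nn\cap[\ee_a,\ee_b]$ is zero. The known cases give $[\zeta,\ee_{\pm c}]\subset\nn\cap\ee_{a+b\pm c}=0$. Choose $h\in[\ee_c,\ee_{-c}]$ above $\partial_y$, where $y\in\Q^n$ and $\pair{a+b}y\neq0$. The known cases also give $[h,\ee_a]\subset\ee_a$ and $[h,\ee_b]\subset\ee_b$. So $h$ acts on these spaces by the scalars $\pair ay$ and $\pair by$. Hence $0=[h,\zeta]=\pair{a+b}y\zeta$.

\emph{In general}, choose a linear form $\phi\colon\Z^n\to\Z$ and a vector $c$ with $\phi(a)=\phi(b)=0$ and $\phi(c)=1$. Then $\ee_b=[\ee_c,\ee_{b-c}]$, and
\[
[\ee_a,\ee_b]\subset[\ee_{a+c},\ee_{b-c}]+[\ee_c,\ee_{a+b-c}]\subset\ee_{a+b},
\]
because all the pairs used are unimodular.
\end{proof}

Let $\g_c$ be the span of the iterated brackets of elements of $\ee_{a_1},\ldots,\ee_{a_k}$ with $\sum a_i=c$.

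\begin{lem}\label{lem:central}
The ideal $\nn$ is central and contained in $\g_0$. Moreover $\g_0=\sum_a[\ee_a,\ee_{-a}]$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:weights}
[\g_c,\ee_u]\subset\ee_{c+u}\qquad\text{if $u$ and $c+u$ are primitive.}
\end{equation}
We argue by induction on the length of a bracket $\zeta\in\g_c$; length one is Lemma \ref{lem:prim}. Let $\zeta=[\zeta',\zeta'']$, with weights $c'$ and $c''$. Choose a basis $(f_i)$ of $\Z^n$ such that $c\in\Z f_1$, and such that the last coordinate $\phi$ vanishes on $c'$ and $c''$. If $\phi(u)=\pm1$, then $c'+u$ and $c''+u$ are primitive, and the Jacobi identity gives the result.

For the other $u$ we use induction on $|\phi(u)|$. Write $u=u'+u''$, with $\phi(u')=\pm1$ and $u''=f_2+\ell f_n$. Here $|\ell|=|\phi(u)|-1$ if $|\phi(u)|\geq2$, and $\ell=1$ if $\phi(u)=0$. The vectors $u'$, $u''$, $c+u'$, $c+u''$ are primitive. By Lemma \ref{lem:prim},
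\[
[\zeta,\ee_u]=[\zeta,[\ee_{u'},\ee_{u''}]]\subset[\ee_{c+u'},\ee_{u''}]+[\ee_{u'},\ee_{c+u''}]\subset\ee_{c+u}.
\]
This proves \eqref{eq:weights}.

It follows that any $h\in\g_0$ above $\partial_y$, $y\in\Q^n$, acts on each $\ee_u$ by $\pair uy$, hence on $\g_c$ by $\pair cy$. So $\g=\bigoplus\g_c$, and $\nn$ is graded. Given $c$, choose $u$ such that $u$ and $c\pm u$ are primitive. By \eqref{eq:weights}, $\nn\cap\g_c$ commutes with $[\ee_u,\ee_{-u}]$; so it is zero if $c\neq0$. By \eqref{eq:weights} again, $\nn\cap\g_0$ is central. Finally $\g_{-a}=\ee_{-a}$ for $a$ primitive, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
The elements of $\nn$ commute with the flows of the root fields, hence with $\rho(E)$. The involution $(-1/x_1,\ldots,-1/x_n)$ belongs to $E$. It acts on $\g$ by conjugation, and sends $e_a(v)$ to $(-1)^{\pair{a}{\mathbf 1}}e_{-a}(-v)$. It acts by $1$ on $\nn$ and by $-1$ on $\g_0/\nn$, so it defines a projection $\omega\colon\g_0\to\nn$. Set $\omega_a(v,w)=\omega([e_a(v),e_{-a}(w)])$. Invariance under the involution shows that $\omega_a$ is antisymmetric. By Lemma \ref{lem:central} it remains to see that $\omega_a=0$.

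Let $z\in2\Z^n\cap a^\perp$ and $w\in\Z^n$. Choose a primitive $b$ orthogonal to $z$ and $w$. The map $x^m\mapsto x^{m+\pair mzb}$ is in $E$ by \eqref{eq:transv}, and it commutes with the involution. It fixes $e_{-a}(r'w)$, and sends $e_a(rv)$ to $e_a(rv-r\pair bvz)$. Hence $\omega_a(rz,r'w)=0$. So there is an antisymmetric $\Q$-bilinear map $\beta_a\colon\Bbbk\times\Bbbk\to\nn$ such that
\[
\omega_a(v,w)=\beta_a\big(\pair av,\pair{-a}w\big).
\]

Now let $(a,b)$ be unimodular, and let $p,q,r\in\Bbbk$. Choose $v$, $w$, $y$ with
\[
\pair av=p,\qquad\pair{-a-b}y=q,\qquad\pair aw=r,\qquad\pair bw=0.
\]
Apply $\omega$ to the Jacobi identity for $e_b(w)$, $e_a(v)$, $e_{-a-b}(y)$. The term $\omega_b(w,\cdot)$ vanishes, and we obtain $\beta_{a+b}(rp,q)=\beta_a(p,rq)$. For $q=1$ this shows that $\beta_a$ is symmetric. So $\beta_a=0$, and $\nn=0$.
\end{proof}

\section{Description of the actions}\label{sec:class}

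\subsection{A finite-dimensional algebra}

Set $S=L\otimes_\Q R$, and $\mathcal W=L\otimes_\Q W=\bigoplus S\,\partial/\partial x_i$, with the $L$-bilinear bracket. Let $\Theta\colon\mathcal W\to\Der(L)$ be the $L$-linear extension of $\theta$. Consider its kernel $\mathfrak h$, and the ideal
\[
J=\{f\in S\,\vert\, f\mathcal W\subset\mathfrak h\}.
\]
If $\rho$ is nontrivial, then $\theta\neq0$, so $J\neq S$.

\begin{lem}\label{lem:ideal}
The ideal $J$ has finite codimension over $L$. It is stable under the derivations $\hat\xi=\theta(\xi)\otimes1+1\otimes\xi$ of $S$, for $\xi\in W$.
\end{lem}

The first assertion follows a classical argument on Lie algebras of vector fields (\emph{see} \cite{Gr}).

\begin{proof}
If $\sum f_i\theta(\xi_i)=\sum g_j\theta(\zeta_j)=0$, expanding the bracket of these two fields gives $\sum f_ig_j\theta([\xi_i,\zeta_j])=0$. So $\mathfrak h$ is a subalgebra, of codimension at most $N$. The kernel $\mathfrak h_1$ of its action on $\mathcal W/\mathfrak h$ also has finite codimension. For $\partial=\partial/\partial x_i$ and $f,g\in S$ one has
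\[
[f\partial,x_ig\partial]-[x_if\partial,g\partial]=2fg\,\partial .
\]
Hence $J$ contains every $f$ such that $f\partial/\partial x_i$ and $x_if\partial/\partial x_i$ are in $\mathfrak h_1$ for all $i$. These $f$ form a subspace of finite codimension.

The map $\Theta$ intertwines $\theta(\xi)\otimes1+1\otimes\mathrm{ad}\,\xi$ and $\mathrm{ad}\,\theta(\xi)$. So the first operator preserves $\mathfrak h$, and the Leibniz rule gives $\hat\xi(J)\subset J$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Let $L'$ be a residue field of $S/J$, and set $m=[L':L]$. In characteristic zero, a derivation of an Artinian ring preserves its maximal ideals. So $\hat\xi$ induces on $L'$ the unique extension of $\theta(\xi)$, and the natural map $\nu\colon R\to L'$ satisfies
\[
\nu\circ\xi=\theta(\xi)\circ\nu\qquad\forall\,\xi\in W.
\]
Its kernel is a proper $W$-stable ideal, hence is zero. So $\nu$ extends to $\Bbbk(x)$.

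Let $\xi$ be a root field. The formal exponential $\exp(t\theta(\xi))$ sends both $L$ and $\nu(\Bbbk(x))$ into $L'(t)$, and these fields generate $L'$. So it is a flow on $L'$. Its time-one map extends both $\rho(\exp\xi)$ and $\nu\circ\exp\xi\circ\nu^{-1}$. It follows that $E$ acts on $L'$, extending $\rho$, in such a way that $\nu$ is equivariant.

A nonconstant element of $L'$ is transcendental over $\Q$, and does not have roots of all orders in $L'$. By the assumption on $\Bbbk$, $\nu$ thus restricts to a morphism $\kappa\colon\Bbbk\to\C$. Hence the point $(\nu x_1,\ldots,\nu x_n)$ generates $L'$ over $L$. Its $m$ distinct conjugates $q_1,\ldots,q_m\in\Omega^n$ define an equivariant rational map $\pi\colon X\dashrightarrow\mathrm{Sym}^m(\PP^n_\C)$.

If $\xi$ is a polynomial vector field with rational coefficients, then $\theta(\xi)q_j=\xi(q_j)$ for all $j$. By interpolation the vectors $(\xi(q_j))_j$ span $\Omega^{nm}$. So the $nm$ coordinates of the $q_j$ are algebraically independent, and $\pi$ is dominant. In particular $\rho$ is injective and $N\geq nm$.

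If $N=n$, then $m=1$ and $\pi$ is generically finite. Its branch divisor is invariant under the Zariski dense group $\SL(n+1;\Z)$, hence is empty. By purity of the branch locus, and since $\PP^n_\C$ is simply connected, $\pi$ is birational.\qed

\medskip

Let us recover the two results of \cite{De} quoted in the introduction. If $\rho$ comes from an automorphism of $\Bir(\PP^n_\C)$, then $\kappa$ is onto, because the group of translations is its own centralizer. If $\rho$ were a nontrivial linear action on a vector space $X$, the $\theta(x_2^j\partial/\partial x_1)$ would be linear vector fields. This is impossible: they send $\nu x_1$ to $(\nu x_2)^j$, so they are linearly independent over $\C$.

\subsection{Proof of Theorem \ref{thm:B}}\label{subsec:B}

If $\rho$ is trivial, take $A=0$. Otherwise set $A=\Omega\otimes_L(S/J)$. The map $R\to A$ gives a ring morphism $\alpha\colon\Bbbk\to A$, and a point $p_0=(x_1,\ldots,x_n)\in(A^\times)^n$.

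Each $p\in(A^\times)^n$ defines an evaluation map $\mathrm{ev}_p\colon\Omega\otimes_\Q R\to A$, which is onto for $p=p_0$. Each $\xi=\sum\xi_i\partial/\partial x_i\in W$ defines a vector field $\xi_A\colon p\mapsto(\mathrm{ev}_p\xi_i)_i$ on $(A^\times)^n\subset P_A$. These fields span the tangent space wherever $\mathrm{ev}_p$ is onto.

On $P_A\times X_\Omega$ consider the fields $\tilde\xi=(\xi_A,\theta(\xi))$. The map $\xi\mapsto\tilde\xi$ is a morphism of Lie algebras. If $\xi$ is a root field, $\tilde\xi$ has a rational flow, given at integer times by the diagonal action of $E$. We call these flows the root flows.

\subsubsection*{Construction of $Z$}
Let $y=(p,x)$ be a point such that $\mathrm{ev}_p$ is onto and $x$ lies over the generic point of $X$. Let $g_t$, $t=(t_1,\ldots,t_k)$, be a composition of $k$ root flows. The rational map $t\mapsto g_t(y)$ is regular at $0$. Choose the composition so that the closure $Z(y)$ of its image has maximal dimension.

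Composing with one more flow does not change $Z(y)$. So $Z(y)$ is irreducible, and it is the smallest closed set through $y$ that is invariant under the root flows. As the root fields generate $W$, all the $\tilde\xi$ are tangent to $Z(y)$. The $\xi_A$ span the tangent space at $p$, so $Z(y)$ dominates $P_A$.

Let $\eta\in X(\Omega)$ be the generic point, $y_0=(p_0,\eta)$, and $Z=Z(y_0)$. Integer times are Zariski dense, so $O$ is the closure of the projection of $Z$ to $X_\Omega$.

We claim that $Z\to P_A$ is generically finite. Let $T$ be the span of the vectors $\tilde\xi(y_0)$, $\xi\in W$. Since $J\mathcal W\subset\mathfrak h$, the projection to the tangent space of $P_A$ is injective on $T$. The Taylor coefficients at $t=0$ of
\[
(d_{y_0}g_t)^{-1}\Big(\frac{\partial}{\partial t_i}\,g_t(y_0)\Big)
\]
are multiples of values at $y_0$ of iterated brackets of fields $\tilde\xi$. So this vector lies in $T$. As $g_t$ is a product map, $t\mapsto g_t(y_0)$ and its projection to $P_A$ have the same generic rank. This proves the claim.

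\subsubsection*{The group $K$}
Let $K$ be the closed subgroup of the $\gamma\in\mathrm{Aut}(A,\alpha)$ such that $\gamma\times\mathrm{id}$ preserves $Z$. Consider two embeddings of $\Omega(Z)$ into an algebraically closed field $\Omega'$ that agree on $\Omega(O)$. They correspond to points $y=(p,x)$ and $y'=(p',x)$ in $Z(\Omega')$. Both $\mathrm{ev}_p$ and $\mathrm{ev}_{p'}$ are onto, since this is an open condition that holds at $p_0$.

Let $f\in\ker\mathrm{ev}_p$ and $\xi\in W$. The field attached to $f\xi$ is tangent to $Z$, and its first component vanishes at $y$. As $Z\to P_A$ is \'etale at $y$, its second component vanishes there too. This means that $f\in\Omega'\otimes_LJ$, where $L\to\Omega'$ is given by $x$. Comparing codimensions, we get $\ker\mathrm{ev}_p=\Omega'\otimes_LJ$. The same holds for $p'$.

Hence $p'=\gamma(p)$ for some $\Omega'$-point $\gamma$ of $\mathrm{Aut}(A,\alpha)$. The map $\gamma\times\mathrm{id}$ commutes with the root flows, so it sends $Z(y)$ to $Z(y')$. Both varieties lie in $Z_{\Omega'}$ and dominate $P_A$, so both are equal to $Z_{\Omega'}$. Thus $\gamma\in K(\Omega')$, and the two embeddings agree on $\Omega(Z)^K$. As we are in characteristic zero, it follows that $\Omega(Z)^K=\Omega(O)$.

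\subsubsection*{The cover $Z\to P_A$}
Write $A$ as a product of local algebras $(A_j,\mathfrak m_j)$. Let $\alpha_j$ be the components of $\alpha$, and let $\kappa_j\colon\Bbbk\to\Omega$ be their residues. Let $T_j$ be the quotient of $\mathfrak m_j/\mathfrak m_j^2$ by the span of the $\alpha_j(c)-\kappa_j(c)$, $c\in\Bbbk$.

A point $p$ of $P_A$ has components $p_j\in A_j^n$, with residues $\bar p_j\in\Omega^n$. The $n$ entries of $p_j-\bar p_j$ define a linear map $\Omega^n\to T_j$. It is onto for $p=p_0$, so $\dim T_j\leq n$. When $\dim T_j=n$, we denote its determinant by $\delta_j(p)$. Taylor's formula gives
\begin{equation}\label{eq:delta}
\delta_j(g(p))=\mathrm{Jac}({}^{\kappa_j}g)(\bar p_j)\;\delta_j(p).
\end{equation}
By Nakayama's lemma and the Chinese remainder theorem, $\mathrm{ev}_p$ is onto as soon as all these linear maps are onto and the $\bar p_j$ are distinct. Away from the hypersurfaces $\delta_j=0$, this fails only in codimension at least $2$.

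Let $B\subset P_A$ be a component of the branch divisor of $Z\to P_A$. A root flow that is regular at the generic point of $B$ at time $0$ preserves $B$, since the flow lifts to $Z$ and the branch divisor has finitely many components. Applied to the translations, this shows that $B$ meets $(A^\times)^n$. It then applies to all the root flows, so every $\xi_A$ is tangent to $B$. Hence $B$ is one of the hypersurfaces $\delta_j=0$.

The complement of these hypersurfaces is the product of an affine space and of copies of $\mathrm{GL}(n;\Omega)$. By purity, $Z$ is birational to a connected finite \'etale cover of it. So $\Omega(Z)$ is generated over $\Omega(P_A)$ by functions $\psi$ satisfying equations $\psi^\ell=\prod\delta_j^{c_j}$.

By \eqref{eq:delta}, $\prod_j\mathrm{Jac}({}^{\kappa_j}g)(\bar p_j)^{c_j}$ is an $\ell$-th power in $\Omega(Z)$ for all $g\in E$. The Jacobian of $\iota$ is $x_1^{-2}$, and that of a suitable signed permutation matrix is $\pm x_1^{-n-1}$. The cover is unramified along the hyperplane where the first coordinate of $\bar p_j$ vanishes. Therefore $\ell$ divides both $2c_j$ and $(n+1)c_j$. If $n$ is even, then $\psi\in\Omega(P_A)$. If $n$ is odd, then up to a factor in $\Omega(P_A)$ the function $\psi$ is a square root $\psi_I$ of a product $\prod_{j\in I}\delta_j$.\qed

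\subsection{Proof of Theorem \ref{thm:C}}

Here $\Lambda=\Z$. By Lemma \ref{lem:gen} the $u_{a,v}(c)$, $c\in\C$, generate $G_n(\C)$. Send $u_{a,v}(c)$ to $\exp(c\,\theta(x^a\partial_v))$; we have to check that the relations are respected.

A word in these generators defines a composition of root flows, which preserves $Z$. On $P_A$ it acts by the tautological action associated with $\C\subset\Omega\subset A$. So a relation acts on $Z$ by a deck transformation over $P_A$. As $Z$ dominates $X$, it suffices to show that this transformation is trivial. For $n$ even there is nothing to prove.

Let $n$ be odd. The flow of $x^a\partial_v$ has Jacobian $(1+tx^a)^{\pair{\mathbf 1}v-1}$. This has a unique rational square root equal to $1$ at $t=0$. By the chain rule, each word $w$ thus comes with a square root $\sqrt{\mathrm{Jac}}(w)$ of its Jacobian. By \eqref{eq:delta}, $w$ multiplies $\psi_I$ by $\prod_{j\in I}\sqrt{\mathrm{Jac}}(w)(\bar p_j)$. If $w$ is a relation, this factor is $(\pm1)^{|I|}$.

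The relation $\iota^2=\mathrm{id}$ lifts to $-\mathrm{Id}$ in $\SL(2;\Z)$, so its sign is $-1$. It holds in $E_n(\Z)$, which acts on $Z$. Hence $|I|$ is even, and every relation acts trivially.\qed

\subsection{Two examples}\label{subsec:ex}

\emph{The assumption $n\geq3$.} Gizatullin extends the action of $\mathrm{PGL}(3;\C)$ on the space $\PP^5_\C$ of conics to an action of $G_2(\C)=\Bir(\PP^2_\C)$ (\cite{Gi}, \emph{see} also \cite{Ur1}). A map $\pi$ as in Theorem \ref{thm:A} would be equivariant under $\mathrm{PGL}(3;\Q)$, hence under $\mathrm{PGL}(3;\C)$ by density. The stabilizer of a smooth conic would then have a finite orbit in $\PP^2_\C$, and it has none.

\smallskip

\emph{The square roots.} Let $n$ be odd. The Jacobian of any $g\in E$ has a rational square root $h_g$, unique up to sign (compare \cite{BH}). So $E_n(\C)$ acts on $X=\C^n\times\C^n\times\C$ by
\[
(x,y,z)\mapsto\big(g(x),\,g(y),\,z\,h_g(x)/h_g(y)\big).
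\]
For this action $\theta(\xi)z=\frac12\big(\mathrm{div}\,\xi(x)-\mathrm{div}\,\xi(y)\big)z$. Take $\xi=x_1\partial_{\epsilon_1+\epsilon_2}$. Its flow is rational, and so is that of $\xi_A$ for every $(A,\alpha)$. But the flow of $\theta(\xi)$ multiplies $z$ by $\big((1-ty_1)/(1-tx_1)\big)^{3/2}$, which is not rational in $t$. Hence this action is not a factor of a tautological action.

\begin{thebibliography}{LMR}

\bibitem[Bi]{Bi} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BH]{BH} J. Blanc, I. Hed\'en, \emph{The group of Cremona transformations generated by linear maps and the standard involution}, Ann. Inst. Fourier 65 (2015).

\bibitem[Ca]{Ca} S. Cantat, \emph{Morphisms between Cremona groups, and characterization of rational varieties}, Compos. Math. 150 (2014).

\bibitem[CC]{CC} S. Cantat, Y. de Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. 6 (2019).

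\bibitem[CX]{CX} S. Cantat, J. Xie, \emph{Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. 220 (2018).

\bibitem[CM]{CM} L. Chen, K. Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. 172 (2023).

\bibitem[Da]{Da} N.-B. Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. 121 (2020).

\bibitem[Dem]{Dem} M. Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ecole Norm. Sup. 3 (1970).

\bibitem[D\'e]{De} J. D\'eserti, \emph{Some properties of the group of birational maps generated by the automorphisms of $\PP^n_\C$ and the standard involution}, arXiv:1403.0346.

\bibitem[DL]{DL} A. Dubouloz, A. Liendo, \emph{Rationally integrable vector fields and rational additive group actions}, Internat. J. Math. 27 (2016).

\bibitem[Gi]{Gi} M. Gizatullin, \emph{On some tensor representations of the Cremona group of the projective plane}, London Math. Soc. Lecture Note Ser. 264 (1999).

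\bibitem[Gr]{Gr} J. Grabowski, \emph{Isomorphisms and ideals of the Lie algebras of vector fields}, Invent. Math. 50 (1978).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LMR]{LMR} A. Lubotzky, S. Mozes, M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[PS]{PS} Yu. Prokhorov, C. Shramov, \emph{Jordan property for groups of birational selfmaps}, Compos. Math. 150 (2014).

\bibitem[Ur1]{Ur1} C. Urech, \emph{On homomorphisms between Cremona groups}, Ann. Inst. Fourier 68 (2018).

\bibitem[Ur2]{Ur2} C. Urech, \emph{Remarks on the degree growth of birational transformations}, Math. Res. Lett. 25 (2018).

\bibitem[Zi]{Zi} S. Zikas, \emph{Rigid birational involutions of $\PP^3$ and cubic threefolds}, J. \'Ec. polytech. Math. 10 (2023).

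\end{thebibliography}

\end{document}
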